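\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[left=1in,right=1in,top=1in,bottom=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\Maj}{\mathfrak M}
\newcommand{\mi}{\mathfrak m}
\newcommand{\dd}{\mathbf d}
\newcommand{\one}{\mathbf 1}

\title[The joint distribution of the digits of primes]{On the joint distribution of the digits of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how many of the base $g$ digits of a prime, taken in arbitrary positions, are jointly equidistributed. Under the Generalized Riemann Hypothesis, pointwise bounds for exponential sums lose their force once half of the digits are involved. Under the same hypothesis, we show that in every large base the proportion $\frac 12$ can be replaced with $1-g^{-\frac 1{12}}$. The proof applies Prachar's bound for primes in short arithmetic progressions to moduli which are signed sums of a few powers of $g$. In every base, the method also gives the Hardy--Littlewood formula in Goldbach's problem for almost all $n$-digit even integers having up to $n-n^{0.99}$ arbitrarily preassigned digits.
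\end{abstract}

\maketitle

\section{Introduction and statement of results}

The digits of prime numbers are a basic test of the randomness of the primes. The last digit of a large prime is coprime to the base, and one expects no other constraint on the digits until nearly all of them have been specified. Two well known results in this direction are the theorem of Mauduit and Rivat \cite{MR} on the sum of the digits of primes, and that of Maynard \cite{M1} on primes with a missing digit.

Fix a base $g\geq 2$, put $X=g^n$, and write an integer $0\leq m<X$ as $m=\sum_{0\leq j<n}d_j(m)g^j$ with $0\leq d_j(m)<g$. For a set of positions $J\subset\{0,\dots,n-1\}$ and a string of digits $\dd=(d_j)_{j\in J}$, we define
$$\A(J,\dd):=\{0\leq m<X: d_j(m)=d_j \text{ for all } j\in J\},\qquad \psi(J,\dd):=\sum_{m\in\A(J,\dd)}\Lambda(m).$$
The expected value of $\psi(J,\dd)$ is $\kappa(\dd)g^{n-|J|}$, where $\kappa(\dd):=1$ if $0\notin J$, and $\kappa(\dd):=\frac g{\phi(g)}\one_{(d_0,g)=1}$ if $0\in J$.

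Much is known when $J$ is small. Following work of Wolke \cite{Wo}, Harman \cite{Ha}, and Harman and K\'atai \cite{HK}, Bourgain \cite{B1,B2} obtained the expected asymptotic in base $2$ for every $\dd$, provided that $|J|\leq cn$ for a small constant $c>0$. Swaenepoel \cite{Sw} extended this to all bases with explicit constants; see also \cite[Section 12]{M2}. Results valid for every $\dd$ are unlikely to pass the proportion $\frac 12$ soon, since they would place primes in all intervals of length $X^{\frac 12-\epsilon}$.

For larger sets $J$ the natural question is whether the asymptotic holds for almost all $\dd$. Equivalently, one asks whether the digits in $J$ of a random prime are jointly distributed like those of a random integer coprime to $g$. Under the Generalized Riemann Hypothesis (GRH) for Dirichlet $L$-functions\footnote{Proofs of GRH were announced at the end of 2026; see \cite{RH} for an account. We have not examined them, and we keep GRH as a hypothesis in our statements.}, the answer is positive for any proportion less than $1$ when the free positions are consecutive. This is the distribution of primes in almost all short intervals and progressions, studied by Selberg \cite{Se} and Prachar \cite{Pr}. In the form which we will use (see also \cite[Section 1]{GY}), Prachar's Theorem states that under GRH, for $1\leq s\leq h\leq x$ and $x\geq 2$,
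\begin{equation}
\sum_{\substack{a\bmod s\\(a,s)=1}}\int_x^{2x}\left|\psi(y+h;s,a)-\psi(y;s,a)-\frac h{\phi(s)}\right|^2dy\ll hx(\log x)^2.
\label{prachar}
\end{equation}

When the free positions are scattered, $\A(J,\dd)$ contains no long arithmetic progression, and one turns to the circle method. In a large base, a function of the digits in $J$ has roughly $g^{|J|}$ significant frequencies, and at a typical frequency GRH bounds the exponential sum over primes by $X^{\frac 34+\epsilon}$. The Cauchy--Schwarz inequality then succeeds only if $g^{|J|}<X^{\frac 12}$, that is for fewer than half of the digits. Our main result is that in a large base, nearly all of the digits can be taken, with no restriction on their positions.

\begin{theorem}
\label{theorem digits}
Assume GRH. There is an absolute constant $g_0$ such that the following holds for each $g\geq g_0$, with some $c=c(g)>0$. For every set of positions $J$ with
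$$|J|\leq \big(1-g^{-\frac 1{12}}\big)n,$$
we have the bound
\begin{equation}
\sum_{\dd}\Big|\psi(J,\dd)-\kappa(\dd)g^{n-|J|}\Big|\ll_g\frac{X}{n^{c}}.
\label{main bound}
\end{equation}
In particular, all but a proportion $O_g(n^{-c})$ of the strings $\dd$ with $\kappa(\dd)\neq 0$ occur as the digits in $J$ of a prime $p<X$.
\end{theorem}

\begin{remark}
Theorem \ref{theorem digits} answers the question for any given proportion less than $1$, in all sufficiently large bases. It does not answer it for arbitrary positions in a small base such as $2$ or $10$. The constant $g_0$ is effective but very large, and we have not tried to optimize it, nor the exponent $\frac 1{12}$. Taking $g=2^\ell$ with $\ell$ large, one does obtain a result on binary digits when the free positions come in aligned blocks of length $\ell$.
\end{remark}

We now turn to Goldbach's problem, for which the method applies in every base. Write
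$$R(N):=\sum_{m+m'=N}\Lambda(m)\Lambda(m'),\qquad \mathfrak S(N):=\sum_{q\geq 1}\frac{\mu^2(q)}{\phi(q)^2}c_q(N),$$
where $c_q$ is the Ramanujan sum, so that $\mathfrak S(N)\geq 1$ for even $N$. Under GRH, Hardy and Littlewood \cite{HL} proved that $O(X^{\frac 12+\epsilon})$ even integers $N<X$ fail to be sums of two primes. Such a bound says something about $\A(J,\dd)$ only if a positive proportion of the digits is free, and this would remain so with any positive exponent in place of $\frac 12$. Kaczorowski, Perelli and Pintz \cite{KPP} treated very short intervals under GRH, and Cumberbatch \cite{Cu} treated integers with missing digits.

\begin{theorem}
\label{theorem goldbach}
Assume GRH, and fix $g\geq 2$. For every set of positions $J$ with $|J|\leq n-n^{0.99}$ and every string $\dd$, we have the bound
\begin{equation}
\frac 1{|\A(J,\dd)|}\sum_{\substack{N\in\A(J,\dd)\\ N\geq 1}}\big|R(N)-\mathfrak S(N)N\big|^2\ll_g\frac{X^2}{n}.
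\label{goldbach bound}
\end{equation}
\end{theorem}

\begin{remark}
If $\A(J,\dd)$ contains an even integer with exactly $n$ digits, then such integers make up a proportion $\gg_g 1$ of this set, and \eqref{goldbach bound} shows that almost all of them satisfy $R(N)\sim\mathfrak S(N)N$. There is no average over $\dd$ here, and the set may have as few as $\exp(O_g((\log X)^{0.99}))$ elements.
\end{remark}

Both theorems rest on one estimate for $S(\theta):=\sum_{m<X}\Lambda(m)e(m\theta)$, where $\theta\in\T:=\mathbb R/\mathbb Z$. Put $Q:=X^{\frac 1{100}}$, and let $\Maj$ be the union of the arcs
$$\Maj(q,a):=\{\theta:\|\theta-a/q\|\leq Q/X\}\qquad(q\leq Q,\ (a,q)=1),$$
which are disjoint for large $n$. On the complement $\mi$ of $\Maj$ we place the measure
$$d\nu(\theta):=X^{-1}|S(\theta)|^2\one_{\mi}(\theta)\,d\theta.$$
Its total mass is $O_g(n)$, by Parseval's identity. The estimate says that $\nu$ gives little mass to those $\theta$ whose expansion is close to zero along many copies of a single pattern.

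\begin{proposition}
\label{proposition main}
Assume GRH, and fix $g\geq 2$. Let $k,\ell,r$ be positive integers with $\ell\leq r\leq n/400$. Let $T\subset[0,r)$ be a set of $t\geq 1$ integers, any two of which differ by at least $\ell$, and let $P\subset[0,n-4r)$ be a set of integers. Suppose that
\begin{equation}
\binom{|P|}{k}\geq 128g^{4r}\qquad\text{and}\qquad g^{-\ell}\leq k\delta\leq\frac 1{32}.
\label{conditions}
\end{equation}
Let $\G$ be the set of $\alpha\in\T$ for which $\|g^{i+j}\alpha\|>\delta$ holds for at most $t|P|/(4k)$ pairs $(i,j)\in P\times T$. Then, uniformly for $\theta_0\in\T$,
$$\nu(\theta_0+\G)\ll_g n^2(32k\delta)^{\frac t2}.$$
\end{proposition}

To prove this we count the solutions of $\|(s-s')\theta\|\leq 1/(2H)$, where $s$ and $s'$ are sums of $k$ powers of $g$. On average over $\nu$, Prachar's Theorem to the modulus $|s-s'|$ shows that there are hardly more solutions than chance would produce. For $\theta\in\G$ however, most of the points $s\theta$ lie in a small part of the circle, and this forces many more. That low entropy forces frequent recurrence is a familiar principle in ergodic theory (see Ornstein and Weiss \cite{OW}), and sums of a few powers of the base were combined with the circle method by Linnik \cite{Li} and Gallagher \cite{G2}.

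From now on, implied constants may depend on $g$, and $n$ is large in terms of $g$. Note that $\log X\asymp n$. For a function $f$ on the integers $0\leq m<X$ we write $\widehat f(\theta):=\sum_m f(m)e(m\theta)$, and we put $v(\theta):=\sum_{0\leq m<X}e(m\theta)$. We will use the standard facts
\begin{equation}
\int_{\|\beta\|>Q/X}|v(\beta)|^2d\beta\ll\frac XQ
\label{tail of v}
\end{equation}
and
\begin{equation}
\Lambda_s(m):=\frac s{\phi(s)}\one_{(m,s)=1}=\sum_{q\mid s}\frac{\mu(q)}{\phi(q)}c_q(m).
\label{ramanujan}
\end{equation}

\section{An application of Prachar's Theorem}

The aim of this section is Proposition \ref{proposition main}. We begin by translating \eqref{prachar} into a statement about $\nu$, in the manner of Gallagher's Lemma \cite{G1}.

\begin{lemma}
\label{lemma flat}
Assume GRH. If $s\geq 1$ and $H$ are integers with $2\leq H\leq Q^{\frac 12}$ and $sH^2\leq X$, then
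$$\nu\Big(\Big\{\theta:\|s\theta\|\leq\frac 1{2H}\Big\}\Big)\ll\frac{n^2}H.$$
\end{lemma}

\begin{proof}
Put $f(m):=\Lambda(m)\one_{(m,s)=1}-\Lambda_s(m)$ for $0\leq m<X$, and $f(m):=0$ for the other integers. Then $f(m)\ll n$. With $h:=sH$, we have the identity
$$s\sum_{x\in\mathbb Z}\Big|\sum_{j=1}^Hf(x+js)\Big|^2=\sum_{\substack{a\bmod s\\(a,s)=1}}\int_{\mathbb R}\Big|\sum_{\substack{y<m\leq y+h\\ m\equiv a\bmod s}}f(m)\Big|^2dy.$$
For $h\leq y<X-h$, the inner sum on the right equals $\psi(y+h;s,a)-\psi(y;s,a)-h/\phi(s)$. By \eqref{prachar}, applied on dyadic intervals, this range contributes $O(hXn^2)$. The other $y$ for which the integrand is nonzero form a set of measure $O(h)$, and contribute $O(hsH^2n^2)=O(hXn^2)$. Parseval's identity now gives
$$\int_\T|\widehat f(\theta)|^2\Big|\sum_{j=1}^He(js\theta)\Big|^2d\theta\ll HXn^2.$$
The sum over $j$ has modulus at least $2H/\pi$ when $\|s\theta\|\leq 1/(2H)$, and so
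\begin{equation}
\int_{\|s\theta\|\leq 1/(2H)}|\widehat f(\theta)|^2d\theta\ll\frac{Xn^2}H.
\label{flat for f}
\end{equation}

It remains to bound $\int_\mi|S-\widehat f|^2$. By \eqref{ramanujan}, we have $\Lambda-f=f_1+f_2+f_3$ on $[0,X)$, where
$$f_1(m):=\Lambda(m)\one_{(m,s)>1},\qquad f_2:=\sum_{\substack{q\mid s\\ q>Q}}\frac{\mu(q)}{\phi(q)}c_q,\qquad f_3:=\sum_{\substack{q\mid s\\ q\leq Q}}\frac{\mu(q)}{\phi(q)}c_q.$$
Trivially $\int_\T|\widehat{f_1}|^2\ll n^3$. The function $f_2$ has period $s\leq X$, and the Ramanujan sums are orthogonal over a period, whence
$$\int_\T|\widehat{f_2}|^2\leq 2X\sum_{\substack{q\mid s\\ q>Q}}\frac 1{\phi(q)}\ll\frac{Xn\tau(s)}Q.$$
Finally $\widehat{c_q}(\theta)=\sum_{(a,q)=1}v(\theta-a/q)$, so \eqref{tail of v} and the triangle inequality give $\int_\mi|\widehat{f_3}|^2\ll\tau(s)^2X/Q$. By the divisor bound, each of these three integrals is $O(XQ^{-\frac 12})=O(X/H)$. Together with \eqref{flat for f}, this proves the lemma.
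\end{proof}

Next we check that conditions at well separated positions are essentially independent.

\begin{lemma}
\label{lemma bohr}
Let $U$ be a finite nonempty set of nonnegative integers, any two of which differ by at least $\ell$, and let $\eta\geq g^{-\ell}$. Partition $\T$ into $M$ half-open arcs of equal length, where $g^j\leq\eta M$ for all $j\in U$. Then at most $(8\eta)^{|U|}M$ of these arcs meet the set
$$B(U,\eta):=\{x\in\T:\|g^jx\|\leq\eta\text{ for all }j\in U\}.$$
\end{lemma}

\begin{proof}
An arc which meets $B(U,\eta)$ is contained in $B(U,2\eta)$. It is therefore enough to show that $B(U,\eta)$ has measure at most $(4\eta)^{|U|}$ whenever $\eta\geq g^{-\ell}$, and in doing so we may suppose that $\eta<\frac 14$. The condition $\|g^jx\|\leq\eta$ defines $g^j$ equally spaced intervals of length $2\eta g^{-j}$, which we call the intervals of level $j$. If $j<j'$ lie in $U$, then an interval of level $j$ meets at most $2\eta g^{j'-j}+2\leq 4\eta g^{j'-j}$ intervals of level $j'$. By induction, $B(U,\eta)$ is covered by at most $(4\eta)^{|U|-1}g^{\max U}$ intervals of level $\max U$, which gives the required bound.
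\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition main}]
We set
$$\eta:=k\delta,\qquad \rho:=(32\eta)^{\frac t2}\leq 1,\qquad H:=g^{2r},\qquad M:=4H,$$
and we partition $\T$ into $M$ equal half-open arcs, which we call cells. Let $\Sigma$ be the set of integers $\sum_{i\in K}g^i$, where $K$ runs over the $k$-element subsets of $P$. These integers are distinct, so $|\Sigma|\geq 8M^2$ by \eqref{conditions}. We sort the elements $s\in\Sigma$ according to the cell which contains $s\theta_0$. This gives a partition of $\Sigma$ into at most $M$ nonempty classes $\Sigma_\omega$. Define
$$W(\theta):=\frac 1{|\Sigma|}\sum_\omega\frac 1{|\Sigma_\omega|}\,\#\Big\{(s,s')\in\Sigma_\omega^2:\ s\neq s',\ \|(s-s')\theta\|\leq\frac 1{2H}\Big\}.$$

We first bound the mean of $W$ from above. For distinct $s,s'\in\Sigma$ we have $1\leq|s-s'|<g^{n-4r}=X/H^2$, and $H\leq Q^{\frac 12}$ since $r\leq n/400$. Thus Lemma \ref{lemma flat} applies to every pair. The weights attached to the pairs add up to at most $1$, and hence
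\begin{equation}
\int_\T W\,d\nu\ll\frac{n^2}H.
\label{upper bound for W}
\end{equation}

We now bound $W(\theta)$ from below when $\theta=\theta_0+\alpha$ with $\alpha\in\G$. If $K$ is a uniformly random $k$-element subset of $P$, then the expected number of pairs $(i,j)\in K\times T$ with $\|g^{i+j}\alpha\|>\delta$ is at most $t/4$. For at least half of the sets $K$ there are therefore at most $t/2$ such pairs, and we call the corresponding $s\in\Sigma$ good. If $s$ is good, then at least $t/2$ elements $j\in T$ satisfy
$$\|g^js\alpha\|\leq\sum_{i\in K}\|g^{i+j}\alpha\|\leq\eta.$$
In other words, $s\alpha\in B(U,\eta)$ for some $U\subset T$ with $|U|\geq t/2$. Since $\eta M\geq g^{2r-\ell}\geq g^r$, Lemma \ref{lemma bohr} shows that the points $s\alpha$ with $s$ good occupy at most $2^t(8\eta)^{\frac t2}M=\rho M$ cells.

Let $\gamma_\omega$ be the number of good elements of $\Sigma_\omega$. By the Cauchy--Schwarz inequality, there are at least $\gamma_\omega^2/(\rho M)-|\Sigma_\omega|$ pairs of distinct $s,s'\in\Sigma_\omega$ for which $s\alpha$ and $s'\alpha$ share a cell. The points $s\theta_0$ and $s'\theta_0$ also share a cell, so these pairs satisfy $\|(s-s')\theta\|\leq 2/M=1/(2H)$. A second application of the Cauchy--Schwarz inequality gives
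$$\sum_\omega\frac{\gamma_\omega^2}{|\Sigma_\omega|}\geq\frac 1{|\Sigma|}\Big(\sum_\omega\gamma_\omega\Big)^2\geq\frac{|\Sigma|}4,$$
and it follows that
\begin{equation}
W(\theta)\geq\frac 1{4\rho M}-\frac M{|\Sigma|}\geq\frac 1{8\rho M}\qquad(\theta\in\theta_0+\G).
\label{lower bound for W}
\end{equation}
As $W$ is nonnegative, \eqref{upper bound for W} and \eqref{lower bound for W} yield $\nu(\theta_0+\G)\ll n^2\rho$.
\end{proof}

\section{Applications to sets of digits}

In this section $I:=\{0,\dots,n-1\}\setminus J$ is the set of free positions. To apply Proposition \ref{proposition main}, we need to find many copies of one pattern inside $I$.

\begin{lemma}
\label{lemma pattern}
Let $I_0\subset\{0,\dots,n-1\}$ have at least $\epsilon n$ elements, where $0<\epsilon\leq 1$. Let $t\geq 1$ be an integer, put $r:=\lceil 2t/\epsilon\rceil$, and suppose that $r\leq\epsilon n/24$. Then there are sets of integers $T\subset[0,r)$ and $P\subset[0,n-4r)$, with
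$$|T|=t,\qquad |P|\geq\frac{\epsilon n}{3r}\Big(\frac\epsilon 9\Big)^t,$$
such that the sums $i+j$ with $(i,j)\in P\times T$ are distinct elements of $I_0$.
\end{lemma}

\begin{proof}
Consider the blocks $[i,i+r)$ with $r\mid i$ and $0\leq i<n-4r$. There are at most $n/r$ of them, and together they contain at least $\epsilon n-4r\geq\frac 56\epsilon n$ elements of $I_0$. Since $t\leq\epsilon r/2$, the blocks with fewer than $t$ elements of $I_0$ account for at most $\frac 12\epsilon n$ of these. Hence at least $\epsilon n/(3r)$ blocks contain $t$ elements of $I_0$. The number of $t$-element subsets of $\{0,\dots,r-1\}$ is at most $(er/t)^t\leq(9/\epsilon)^t$, and the pigeonhole principle completes the proof.
\end{proof}

We now locate the frequencies of a function which does not depend on the free digits. Put $D(x):=\sum_{0\leq d<g}e(dx)$. From $|D(x)|\leq g-2+2|\cos\pi x|\leq g-8\|x\|^2$ and the formula for a geometric sum, we have
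\begin{equation}
|D(x)|\leq g\exp\big(-8\|x\|^2/g\big),\qquad |D(x)|\leq\frac 1{2\|x\|}.
\label{bounds for D}
\end{equation}
Suppose that $b(m)$ does not depend on the digits of $m$ in a set of positions $K$. Then
\begin{equation}
\widehat b(\theta)=\widehat{b_K}(\theta)\prod_{i\in K}D(g^i\theta),
\label{factorization}
\end{equation}
where $b_K$ agrees with $b$ on the $Xg^{-|K|}$ integers whose digits in $K$ are zero, and vanishes elsewhere.

\begin{lemma}
\label{lemma frequencies}
Suppose that $|b|\leq 1$, and that $b$ does not depend on the digits in a nonempty set of positions $I_0$. Let $0<\sigma\leq 1$ and $\delta>0$ satisfy $\sigma\delta^2g\geq 2$. If $\mathcal E$ is the set of $\theta$ such that $\|g^i\theta\|>\delta$ for at least $\sigma|I_0|$ elements $i\in I_0$, then
$$\int_{\mathcal E}|\widehat b(\theta)|^2d\theta\leq 2^{-\sigma|I_0|}X.$$
\end{lemma}

\begin{proof}
Let $u:=\lceil\sigma|I_0|\rceil$, and let $K\subset I_0$ have $u$ elements. By \eqref{bounds for D}, \eqref{factorization} and Parseval's identity, the integral of $|\widehat b|^2$ over those $\theta$ with $\|g^i\theta\|>\delta$ for all $i\in K$ is at most $(2\delta)^{-2u}Xg^{-u}$. There are at most $(e/\sigma)^u$ sets $K$, and $e/(4\sigma\delta^2g)\leq\frac 12$.
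\end{proof}

Proposition \ref{proposition main} will take care of the minor arcs. The following lemma plays the same role for the major arcs with large denominators.

\begin{lemma}
\label{lemma rationals}
Fix $0<\epsilon\leq 1$ and $\delta$ with $g^{-1}\leq\delta\leq\epsilon/400$. Let $\G'$ be the set of $\theta$ such that $\|g^i\theta\|\leq\delta$ for at least $\epsilon n/2$ integers $0\leq i<n$. There is $c_1=c_1(g,\epsilon)>0$ such that for squarefree $q$ with $g^2\leq q\leq X$, and for any $\beta\in\T$,
$$\#\{a\bmod q: a/q+\beta\in\G'\}\ll_\epsilon q^{1-c_1}.$$
\end{lemma}

\begin{proof}
Put $w:=\lfloor\log q/\log g\rfloor-1\geq 1$ and $u:=\lceil\epsilon w/8\rceil$. We cover $[0,n)$ by at most $2n/w$ disjoint windows $[i,i+w)$ with $i\geq 0$. Call such a window rich for $\theta$ if $\|g^{i+j}\theta\|\leq\delta$ for at least $u$ integers $0\leq j<w$. The windows which are not rich account for at most $\epsilon n/4$ of the positions at which this inequality holds. Thus each $\theta\in\G'$ has at least $\epsilon n/(4w)$ rich windows.

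Now fix a window, and let $a$ be a uniformly random residue modulo $q$. Then $g^i(a/q+\beta)$ is uniformly distributed on $M:=q/(q,g^i)$ equally spaced points. Since $q$ is squarefree we have $M\geq q/g\geq g^w$, so that $g^j\leq\delta M$ for $j<w$. By Lemma \ref{lemma bohr} with $\ell=1$, the probability that the window is rich for $a/q+\beta$ is at most
$$\binom wu(8\delta)^u\leq\Big(\frac{64e\delta}\epsilon\Big)^u\leq 2^{-\epsilon w/8}.$$
By Markov's inequality, the probability that $a/q+\beta\in\G'$ is at most $8\epsilon^{-1}2^{-\epsilon w/8}$. The lemma follows with $c_1:=\epsilon\log 2/(8\log g)$.
\end{proof}

With these lemmas in hand we can prove the two theorems.

\begin{proof}[Proof of Theorem \ref{theorem digits}]
We first choose the parameters. Put
$$\epsilon:=g^{-\frac 1{12}},\qquad k:=\Big\lceil\frac{1200}\epsilon\Big\rceil,\qquad \delta:=3\Big(\frac kg\Big)^{\frac 12},\qquad t:=\Big\lceil\frac{11\log n}{\log g}\Big\rceil,\qquad r:=\Big\lceil\frac{2t}\epsilon\Big\rceil.$$
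Both $k\delta$ and $\delta/\epsilon$ lie between absolute constant multiples of $g^{-\frac 38}$. We may therefore take $g_0$ so large that for $g\geq g_0$,
\begin{equation}
g^{-1}\leq\delta\leq\frac\epsilon{400},\qquad 32k\delta\leq g^{-0.37},\qquad \frac{11\log 9}{\log g}<\frac 1{12}-\frac 1{13}.
\label{large base}
\end{equation}
As $|I|\geq\epsilon n$ and $r\ll\log n$, Lemma \ref{lemma pattern} provides sets $T$ and $P$ with $P+T\subset I$ and
$$|P|\gg\frac{n^{\frac 1{12}-\frac{11\log 9}{\log g}}}{\log n}.$$
Hence $|P|\geq n^{\frac 1{13}}$ for large $n$. It follows that $\binom{|P|}k\gg n^{92/\epsilon}$, whereas $g^{4r}\ll n^{88/\epsilon}$. The conditions \eqref{conditions} thus hold with $\ell=1$, and the set $\G$ of Proposition \ref{proposition main} satisfies
\begin{equation}
\nu(\G)\ll n^2g^{-0.185t}\leq n^{-0.035}.
\label{mass of G}
\end{equation}

For $m\in\A(J,\dd)$, let $b(m)$ be the sign of $\psi(J,\dd)-\kappa(\dd)g^{n-|J|}$. The function $b$ does not depend on the digits in $I$. The sum of $\Lambda_g$ over $\A(J,\dd)$ equals $\kappa(\dd)g^{n-|J|}$, so the left hand side of \eqref{main bound} is
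$$\sum_{0\leq m<X}\big(\Lambda(m)-\Lambda_g(m)\big)b(m).$$

We next replace $\Lambda_g$ with $\lambda:=\sum_{q\leq Q_0}\frac{\mu(q)}{\phi(q)}c_q$, where $Q_0:=n^{\frac 13}$. By \eqref{ramanujan}, the difference $\lambda-\Lambda_g$ only involves squarefree $q\leq Q_0$ with $q\nmid g$. For such $q$ and for $(a,q)=1$, we have $\|g^ia/q\|\geq 1/q$ for every $i$. Thus \eqref{bounds for D} and \eqref{factorization} with $K=I$ give $|\widehat b(a/q)|\leq X\exp(-8\epsilon n^{\frac 13}/g)$, and
\begin{equation}
\sum_{0\leq m<X}\big(\lambda(m)-\Lambda_g(m)\big)b(m)\ll XQ_0\exp\big(-8\epsilon n^{\frac 13}/g\big)\ll\frac Xn.
\label{small moduli}
\end{equation}

We are left with
\begin{equation}
\sum_{0\leq m<X}\big(\Lambda(m)-\lambda(m)\big)b(m)=\int_\T\big(S(\theta)-\widehat\lambda(\theta)\big)\overline{\widehat b(\theta)}\,d\theta.
\label{parseval}
\end{equation}
Let $S^*(\theta):=\frac{\mu(q)}{\phi(q)}v(\theta-a/q)$ when $\theta\in\Maj(q,a)$ with $Q_0<q\leq Q$, and $S^*(\theta):=0$ otherwise. Write
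$$S-\widehat\lambda=F+E,\qquad F:=S\one_\mi+S^*.$$
The function $E$ is made up of the error term in \eqref{major approximation} below, on a set of measure $O(Q^3/X)$, and of the terms $\frac{\mu(q)}{\phi(q)}v(\theta-a/q)$ of $\widehat\lambda$ outside their own arcs $\Maj(q,a)$. By \eqref{tail of v}, its $L^2$ norm is $O(Q^{\frac 72}n^2+Q_0(X/Q)^{\frac 12})$. Since $\int_\T|\widehat b|^2\leq X$, the contribution of $E$ to \eqref{parseval} is $O(XQ^{-\frac 14})$.

Let $\G'$ be as in Lemma \ref{lemma rationals}, which applies by \eqref{large base}. Then
$$\int_{\G'}|S^*|^2\ll\sum_{Q_0<q\leq Q}\frac{q^{1-c_1}}{\phi(q)^2}\int_\T|v|^2\ll XQ_0^{-c_1}.$$
Combining this with \eqref{mass of G}, we find that for some $c=c(g)\in(0,1)$,
\begin{equation}
\int_{\G\cap\G'}|F\,\widehat b|\leq X^{\frac 12}\Big(\int_{\G\cap\G'}|F|^2\Big)^{\frac 12}\ll\frac X{n^{c}}.
\label{inside}
\end{equation}
If $\theta\notin\G$, then $\|g^i\theta\|>\delta$ for more than a proportion $1/(4k)$ of the positions $i\in P+T$. If $\theta\notin\G'$, then the same inequality holds for more than half of the positions $i\in I$. We have $\delta^2g=9k$, so Lemma \ref{lemma frequencies} applies in both cases. As $\int_\T|F|^2\ll Xn$, we obtain
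\begin{equation}
\int_{\T\setminus(\G\cap\G')}|F\,\widehat b|\ll Xn^{\frac 12}\Big(2^{-\frac{t|P|}{4k}}+2^{-\frac{|I|}2}\Big)^{\frac 12}\ll\frac Xn.
\label{outside}
\end{equation}
The estimates \eqref{small moduli}--\eqref{outside} prove \eqref{main bound}. The last assertion of the theorem follows because the proper prime powers contribute $O(X^{\frac 12})$ to $\sum_\dd\psi(J,\dd)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem goldbach}]
By \eqref{major goldbach} below, the major arcs produce $\mathfrak S(N)N$ with an acceptable error for each $N$. We treat the minor arcs by expanding the square, as in \cite{KPP}. Writing $\A=\A(J,\dd)$, we get
\begin{equation}
\frac 1{|\A|}\sum_{N\in\A}\Big|\int_\mi S(\theta)^2e(-N\theta)\,d\theta\Big|^2\leq X^2\iint\Phi(\theta-\theta_0)\,d\nu(\theta)\,d\nu(\theta_0),
\label{expanded square}
\end{equation}
where $\Phi(\alpha):=\prod_{i\in I}g^{-1}|D(g^i\alpha)|\leq 1$. Put $\mathcal B:=\{\alpha:\Phi(\alpha)\geq n^{-4}\}$. Since $\nu(\T)\ll n$, the double integral is
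\begin{equation}
\ll n^{-2}+n\sup_{\theta_0}\nu(\theta_0+\mathcal B).
\label{reduction}
\end{equation}
By \eqref{bounds for D}, every $\alpha\in\mathcal B$ satisfies
\begin{equation}
\sum_{i\in I}\|g^i\alpha\|^2\leq g\log n.
\label{sum of squares}
\end{equation}

Let $\ell:=\lceil\log n/\log g\rceil$ and $\epsilon:=n^{-0.011}$. For large $n$, some residue class modulo $\ell$ meets $I$ in a set $I_0$ of at least $\epsilon n$ elements. We apply Lemma \ref{lemma pattern} to $I_0$ with $t=30$. This gives $r\asymp n^{0.011}$, a pattern $T$ whose elements differ by at least $\ell$, and a set $P$ with $|P|\gg\epsilon^{32}n=n^{0.648}$. Now take
$$k:=r,\qquad\delta:=n^{-0.311}.$$
Then $\binom{|P|}k\geq(|P|/r)^r\geq 128g^{4r}$ and $k\delta\asymp n^{-0.3}$, so \eqref{conditions} holds. For $\alpha\in\mathcal B$, the number of pairs $(i,j)\in P\times T$ with $\|g^{i+j}\alpha\|>\delta$ is $O(n^{0.622}\log n)$ by \eqref{sum of squares}, while $t|P|/(4k)\gg n^{0.637}$. Hence $\mathcal B\subset\G$ for large $n$, and Proposition \ref{proposition main} gives
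$$\nu(\theta_0+\mathcal B)\ll n^2\big(n^{-0.3}\big)^{15}=n^{-\frac 52}.$$
Inserting this in \eqref{reduction} and \eqref{expanded square}, we obtain \eqref{goldbach bound}.
\end{proof}

\appendix
\section{The major arcs}

For completeness we derive the two classical major arc estimates used above.

\begin{lemma}
Assume GRH. For $\theta=a/q+\beta\in\Maj(q,a)$ we have
\begin{equation}
S(\theta)=\frac{\mu(q)}{\phi(q)}v(\beta)+O\big(X^{\frac 12}Q^2n^2\big),
\label{major approximation}
\end{equation}
and for $1\leq N<X$ we have
\begin{equation}
R(N)=\mathfrak S(N)N+\int_\mi S(\theta)^2e(-N\theta)\,d\theta+O\big(XQ^{-\frac 12}\big).
\label{major goldbach}
\end{equation}
\end{lemma}

\begin{proof}
Under GRH, $\psi(x;q,a')=x/\phi(q)+O(X^{\frac 12}n^2)$ for $(a',q)=1$ and $x\leq X$ (see \cite[Chapter 20]{Da}). We split $S(\theta)$ into residue classes modulo $q$ and sum by parts in each reduced class. The main terms add up to $\mu(q)v(\beta)/\phi(q)$, and the total error is $O(q(1+|\beta|X)X^{\frac 12}n^2)$. This is \eqref{major approximation}.

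For $N<X$ we have $R(N)=\int_\T S(\theta)^2e(-N\theta)\,d\theta$ and $\int_\T v(\beta)^2e(-N\beta)\,d\beta=N+1$. Since $\Maj$ has measure $O(Q^3/X)$, it follows from \eqref{major approximation} and \eqref{tail of v} that
$$\int_\Maj S(\theta)^2e(-N\theta)\,d\theta=\sum_{q\leq Q}\frac{\mu^2(q)}{\phi(q)^2}c_q(N)\Big(N+O\Big(\frac XQ\Big)\Big)+O\big(X^{\frac 12}Q^5n^2\big).$$
For squarefree $q$ we have $|c_q(N)|\leq(q,N)$, and so for any $Y\geq\frac 12$,
$$\sum_{q>Y}\frac{\mu^2(q)}{\phi(q)^2}|c_q(N)|\ll\sum_{d\mid N}d\sum_{\substack{q>Y\\ d\mid q}}q^{-\frac 74}\ll\tau(N)Y^{-\frac 34}.$$
Using this with $Y=\frac 12$ and with $Y=Q$, together with the divisor bound, we arrive at \eqref{major goldbach}.
\end{proof}

\end{document}
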